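\documentclass[11pt]{llncs}
\usepackage{amsmath,amsfonts,amssymb,cite,hyperref}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}

\let\doendproof\endproof
\renewcommand\endproof{~\hfill$\qed$\doendproof}
\DeclareMathOperator{\polygon}{\mathsf{polygon}}
\DeclareMathOperator{\loss}{\mathsf{loss}}

\title{Subexponential Bounds for the Parametric Closure Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The parametric closure problem asks for the sequence of maximum-weight downsets of a partial order whose weights depend linearly on a parameter. We prove that for every order with $n$ elements and $m$ covering pairs this sequence has length $2^{O(\sqrt{n\log(2+m/n)})}$, and that the exponent is optimal up to a constant factor whenever $n\le m\le n\log^{O(1)}n$. Consequently, parametric minimum cut in a network with $m$ arcs has $2^{O(\sqrt m)}$ breakpoints, matching a lower bound of Carstensen from 1983. We also show that the exponent in Eppstein's polynomial bound for bounded treewidth must grow linearly with the treewidth, and we reduce his bound for width $w$ from $O(n^{w-1}+n\log n)$ to $O(n\log^{w-2}n)$.
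\end{abstract}

\section{Introduction}

When the weights of a combinatorial optimization problem are linear functions of a parameter, the optimal value is a piecewise linear function of that parameter. The number of its pieces is the size of the answer to the \emph{parametric} problem, in which we want an optimal solution for every parameter value. It also controls the cost of \emph{bicriterion} optimization, in which we maximize a quasiconvex function of two sums of weights. For spanning trees this number is polynomial, and for shortest paths it is quasipolynomial. In this paper we study it for closures and minimum cuts, where the worst case turns out to be exponential in the square root of the input size.

\subsection{Closures and parametric closures}

If a directed graph has an edge from $u$ to $v$, we say that $u$ \emph{requires} $v$. A \emph{closure} is a vertex set that contains everything its members require. The downsets of a partial order are the closures of its \emph{covering graph}, which has an edge from each element to each element that it covers. Conversely, contracting strong components and deleting transitive edges turns any directed graph into a covering graph with the same closures and no more vertices or edges. We use the two descriptions interchangeably. Connectivity, degree and treewidth always ignore edge directions.

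Give each vertex $v$ a weight $a_v\lambda+b_v$. Following Eppstein~\cite{Epp}, let $\polygon(G)$ be the convex hull of the points $\sum_{v\in S}(a_v,b_v)$, taken over all closures $S$ of $G$. Its upper hull lists the maximum-weight closures in order of $\lambda$, and every quasiconvex function of the two sums is maximized at one of its vertices. The \emph{complexity} of the instance is the number of vertices of $\polygon(G)$. With $d$ parameters, each vertex has a coefficient vector in $\mathbb R^{d+1}$, and the complexity is the number of vertices of the corresponding polytope.

\subsection{Related work}

Eppstein~\cite{Epp} introduced the problem. He proved complexity bounds of $O(n\log n)$ for semiorders, $O(n)$ for series-parallel orders, $O(n^2)$ for polytrees, $O(n^{t+2})$ for treewidth $t$, and $O(n^{w-1}+n\log n)$ for width $w$. He asked for a nontrivial upper bound for arbitrary orders, for a superlinear lower bound, and whether the exponent has to depend on $t$.

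Closures and minimum cuts are interchangeable by the reductions of Rhys~\cite{Rhy} and Picard~\cite{Pic}, so results on parametric cuts bear on these questions.
\begin{itemize}
\item Carstensen~\cite{Car} constructed parametric networks whose number of breakpoints is exponential in the number of nodes, and so in the square root of the number of arcs; see also Mulmuley~\cite{Mul}. The reduction to closures uses one element per arc. It therefore already gives $n$-element orders of complexity $2^{\Omega(\sqrt n)}$, although these have large treewidth.
\item If only the source and sink arcs vary, and they vary monotonically, there are only linearly many breakpoints~\cite{GGT}. With two parameters this fails: Allman, Lo and McCormick~\cite{ALM} gave dense monotone networks in which every cut is optimal somewhere, and Klimm, Lippke and Warode~\cite{KLW} recently achieved this with polynomially many bits.
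\item Other upper bounds assume small integer weights or few edge directions~\cite{OR,MW}; see~\cite{Survey} for a survey.
\end{itemize}
We know of no earlier $2^{o(n)}$ bound for arbitrary $n$-element orders, and of no $2^{o(m)}$ bound for arbitrary $m$-arc networks.

\subsection{New results}

Throughout, $n$ is the number of elements, $m$ is the number of covering pairs, and logarithms are to base two.

\begin{description}
\item[Arbitrary partial orders.] Our main result (Theorem~\ref{thm:upper}) is that $\polygon(P)$ has complexity
\[
2^{O\left(\sqrt{n\log(2+m/n)}\right)}
\]
and can be constructed in time of the same form. This is at most $2^{O(\sqrt{n\log n})}$, and at most $2^{O(\sqrt{n+m})}$. The complexity bound extends to any number of parameters.

\item[Minimum cuts.] The worst-case number of breakpoints of a parametric minimum cut with $m$ arcs is $2^{\Theta(\sqrt m)}$ (Corollary~\ref{cor:cut}).

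\item[Lower bounds.] The exponent in the main result is optimal up to a constant factor for $n\le m\le n\log^{O(1)}n$ (Theorem~\ref{thm:lower}). In particular, some orders have complexity $2^{\Omega(\sqrt{n\log\log n})}$. Thus the bound inherited from Carstensen is not the truth for dense orders, and the logarithm cannot simply be removed.

\item[Bounded treewidth.] For treewidth $t$ and size $M=n+m$, the worst-case complexity is $(2M/t^2)^{\Theta(t)}$ throughout the range $1\le t\le\sqrt M$ (Theorem~\ref{thm:treewidth}). So $\polygon(P)$ cannot be listed in fixed-parameter-tractable time. Even polytrees can have complexity $\Omega(n^{\log 3})$ (Theorem~\ref{thm:polytree}).

\item[Bounded width.] For each fixed width $w\ge2$ the complexity is $O(n\log^{w-2}n)$ (Theorem~\ref{thm:width}). For $w=2$ this is linear, and hence optimal.
\end{description}

We have not closed the gap between $\sqrt{n\log\log n}$ and $\sqrt{n\log n}$ in the exponent for the densest orders. We also do not improve the bound for semiorders.

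\section{Preliminaries: branching}

The following one-parameter fact underlies the recursive algorithms of~\cite{Epp}. To \emph{branch} on a vertex set $B$ is to consider each way of prescribing which members of $B$ belong to a closure, discarding the prescriptions that no closure satisfies. In each branch, delete the vertices reachable from an included member of $B$ and the vertices that can reach an excluded member. The connected components that remain, over all branches, are the \emph{children} of the graph.

\begin{lemma}\label{lem:branch}
The complexity of a graph is at most $2^{|B|}$ plus the sum of the complexities of its children.
\end{lemma}

\begin{proof}
The closures in one branch consist of the vertices forced in, together with one closure from each remaining component. Their polygon is a translate of the Minkowski sum of the polygons of those components, or a point if there are none. The whole polygon is the hull of the union over all branches. Both the Minkowski sum and the hull of the union of two convex polygons have at most as many vertices as the two polygons together, and both can be computed in linear time~\cite{Epp}.
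\end{proof}

For lower bounds we use a simple observation. Suppose that no closure has maximum weight at two different members of a set of $k$ parameter values. Then the complexity is at least $k$, because each of these values is optimized by some vertex of the polygon.

\section{Arbitrary partial orders}

The plan is to cut the parameter space into cells, inside each of which all \emph{small} connected vertex sets have nearly fixed relative weights. We will show that the optimal closures from one cell can be told apart by repeatedly asking about a \emph{large} set that they all treat as a unit. The square root comes from balancing the number of small sets against the number of disjoint large sets.

\subsection{Atoms of a family of closures}

Fix a directed graph $G$ with $n$ vertices.

\begin{definition}
Let $\mathcal F$ be a family of at least two closures. A vertex is \emph{undecided} if it lies in some but not all members of $\mathcal F$, and \emph{decided} otherwise. Delete the decided vertices, and delete each edge for which some member of $\mathcal F$ contains exactly one endpoint. The vertex sets of the remaining components are the \emph{atoms} of $\mathcal F$. Let $\mathcal L(\mathcal F)$ consist of the closures that agree with the members of $\mathcal F$ on the decided vertices, and that contain or avoid each atom entirely.
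\end{definition}

Every atom is connected. The family $\mathcal L(\mathcal F)$ contains $\mathcal F$ and is closed under unions and intersections. Our first lemma says that nearly optimal closures have light atoms. It is a relative of the variable-fixing principle in Tardos's strongly polynomial flow algorithm~\cite{Tar}.

\begin{lemma}\label{lem:light}
Let $w$ assign real weights to the vertices. Suppose that every member of $\mathcal F$ has weight within $\delta$ of the maximum weight in $\mathcal L(\mathcal F)$. Then $|w(A)|\le(n+1)\delta$ for every atom $A$.
\end{lemma}

\begin{proof}
For $S\in\mathcal L(\mathcal F)$, let $\loss(S)\ge0$ be the amount by which $w(S)$ falls short of that maximum. We have
\[
\loss(S\cup T)+\loss(S\cap T)=\loss(S)+\loss(T),
\]
so the loss of a union or intersection is at most the sum of the losses.

Choose a member of $\mathcal F$ that contains $A$ and one that avoids $A$. For each other atom $A'$ joined to $A$ by an edge, also choose a member that contains exactly one of $A$ and $A'$; one exists because that edge was deleted. At most $n+1$ members are chosen. Let $X$ be the intersection of those that contain $A$, and let $Y$ be the union of those that avoid $A$. Both $Y$ and $X\cup Y$ have loss at most $(n+1)\delta$.

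We claim that $Y\cup A$ is a closure. Let $u\in A$ require $v\notin A$. If $v$ is decided, it lies in every member of $\mathcal F$, since some member contains $u$. Otherwise a chosen member contains exactly one of $u$ and $v$, and as a closure it must contain $v$ and avoid $A$. In both cases $v\in Y$.

We claim also that $(X\cup Y)\setminus A$ is a closure. Let $u\notin A$ require $v\in A$. Then $u\notin Y$, since $v\notin Y$. If $u$ is decided, it lies in no member of $\mathcal F$, since some member avoids $v$. Otherwise a chosen member contains $v$, and hence $A$, but not $u$. In both cases $u\notin X$.

Both of these closures lie in $\mathcal L(\mathcal F)$. Their losses $\loss(Y)-w(A)$ and $\loss(X\cup Y)+w(A)$ are therefore nonnegative, which proves the bound.
\end{proof}

\subsection{Partitioning the parameter space}

Now let each vertex $v$ have a coefficient vector $p_v\in\mathbb R^{d+1}$. For $c\in\mathbb R^{d+1}$ write $w_c(S)=\sum_{v\in S}c\cdot p_v$. Fix an integer $s\ge1$ and put $K=3n^2$.

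\begin{definition}
A vertex set is \emph{small} if it is connected and has at most $s$ vertices. The \emph{tests} are the linear functions
\[
c\mapsto K\,w_c(A)-j\,w_c(B),
\]
where $A$ and $B$ are small and $j$ is an integer with $|j|\le K$. Two vectors are \emph{alike} if every test has the same sign (positive, negative or zero) at both.
\end{definition}

\begin{lemma}\label{lem:cell}
Let $\mathcal F$ be a family of closures. Suppose that each $S\in\mathcal F$ has a vector $c_S$ for which $S$ is a maximum-weight closure and is strictly heavier than all other members of $\mathcal F$. If the vectors $c_S$ are all alike, then $|\mathcal F|\le2^{n/s}$.
\end{lemma}

\begin{proof}
We first show that, if $|\mathcal F|\ge2$, then some atom has more than $s$ vertices. Suppose instead that all atoms are small. Fix $S_0\in\mathcal F$, let $w=w_{c_{S_0}}$, and let $B$ be an atom that maximizes $|w(B)|$. The members of $\mathcal F$ differ only by atoms and do not all have the same weight, so $w(B)\ne0$. By the test with $A=B$ and $j=0$, all the numbers $w_{c_S}(B)$ have the same sign. Scale each $c_S$ by a positive factor so that these numbers all equal $1$ or all equal $-1$.

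For any atom $A$, the ratio $w(A)/w(B)$ lies in an interval $[j/K,(j+1)/K]$ with $-K\le j<K$. The tests place $w_{c_S}(A)/w_{c_S}(B)$ in the same interval. Hence $|w(A)-w_{c_S}(A)|\le1/K$. Any $S\in\mathcal F$ and $T\in\mathcal L(\mathcal F)$ differ by at most $n$ atoms, so
\[
w(T)-w(S)\le w_{c_S}(T)-w_{c_S}(S)+\frac nK\le\frac nK.
\]
Lemma~\ref{lem:light} now gives $1=|w(B)|\le n(n+1)/K<1$, a contradiction.

We finish by proving, by induction on $u$, that a family satisfying the hypothesis with at most $u$ undecided vertices has at most $2^{u/s}$ members. This is clear if it has at most one member. Otherwise take an atom with more than $s$ vertices, and split the family into the members that contain it and the members that avoid it. Each part satisfies the hypothesis and has at most $u-s$ undecided vertices. The family therefore has at most $2\cdot2^{(u-s)/s}=2^{u/s}$ members.
\end{proof}

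\subsection{The general bound}

\begin{theorem}\label{thm:upper}
A directed graph with $n\ge2$ vertices and $m$ edges, whose weights depend linearly on $d$ parameters, has complexity
\[
2^{O\left(\sqrt{dn\log(2+m/n)}\;+\;d\log n\right)}.
\]
For $d=1$, its polygon can be constructed in time $2^{O(\sqrt{n\log(2+m/n)})}$.
\end{theorem}

\begin{proof}
Let $k=\lfloor m/n\rfloor+1$. Replace each vertex $v$ of degree greater than $k$ by a directed cycle of $\lceil\deg(v)/k\rceil$ vertices, each taking at most $k$ of the edges of $v$. Give one of them the weight of $v$ and the others weight zero. This does not change the polytope. The new graph has at most $n+2m/k\le3n$ vertices and maximum degree at most $\Delta=k+2$. From now on $n$ denotes its number of vertices.

A connected set of $j$ vertices is the vertex set of a walk of length $2(j-1)$. So each vertex lies in at most $\Delta^{2s}$ small sets, and there are at most $H=7n^4\Delta^{4s}$ tests. The tests that are not identically zero define hyperplanes through the origin of $\mathbb R^{d+1}$. These have at most $2\sum_{i\le d}\binom{H-1}{i}\le2H^d$ open cells, and any two vectors in one cell are alike.

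Each vertex of the polytope is the unique maximizer of $x\mapsto c\cdot x$ for a nonempty open set of vectors $c$. Choose one such vector lying in an open cell, and one closure that projects to the vertex. Lemma~\ref{lem:cell} applies to the closures chosen for any one cell. The complexity is therefore at most
\[
2\left(7n^4\Delta^{4s}\right)^d\,2^{n/s}.
\]
Taking $s=\bigl\lceil\sqrt{n/(d\log\Delta)}\,\bigr\rceil$ gives the stated bound.

For $d=1$, the method of Eisner and Severance~\cite{ES} constructs a convex polygon using a constant number of linear optimizations per vertex. Here each optimization is a maximum closure problem, which takes polynomial time~\cite{Pic}.
\end{proof}

The same time bound applies to bicriterion closure problems, by evaluating the objective at each vertex.

\begin{corollary}\label{cor:cut}
Let a network have $m$ arcs whose capacities are linear functions of $\lambda$. On the interval where all capacities are nonnegative, the value of a minimum $s$--$t$ cut has $2^{O(\sqrt m)}$ breakpoints. This is optimal up to the constant in the exponent.
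\end{corollary}

\begin{proof}
Discard isolated nodes, and let $x$ be the indicator vector of the source side of a cut. The negated capacity of the cut is $\sum_{uv}c_{uv}(x_ux_v-x_u)$. After we substitute $x_s=1$ and $x_t=0$, the linear terms become vertex weights. For each remaining product add a vertex of weight $c_{uv}$ that requires $u$ and $v$, as in~\cite{Rhy}. Since $c_{uv}\ge0$, a maximum closure may take this vertex whenever it takes $u$ and $v$. So the negated minimum cut value differs by a linear function of $\lambda$ from the maximum closure weight in a graph with $O(m)$ vertices and edges. Theorem~\ref{thm:upper} gives the upper bound. The lower bound is that of~\cite{Car,Mul}.
\end{proof}

\section{Lower bounds for arbitrary partial orders}

We construct a graph whose optimal closure reads off $N$ bits of the parameter. As in the known constructions for cuts, each bit has to be informed of all earlier bits, which at first costs about $N^2$ vertices. The new ingredient is a gadget that sends $b$ bits to many recipients with only a constant number of vertices per recipient. It uses a variant of the decomposition of the hypercube into large induced matchings; see Fox, Huang and Sudakov~\cite{FHS}.

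\subsection{Digits and scales}

Fix $b\ge1$ and put $D=2^b$ and $Q=D^{D^2}$. Let $L$ be a multiple of $bQ$, and let $N=DL$. Divide the positions $1,\dots,N$ into consecutive blocks in three ways: into \emph{digits} of $b$ positions, into \emph{groups} of $Q$ positions, and into $D$ \emph{epochs} of $L$ positions. Every digit and every group lies within one epoch. A string $\beta\in\{0,1\}^N$ gives the $j$th digit a value $v_j\in\{0,\dots,D-1\}$, read with the most significant bit first.

Let $\gamma\ge3$ be a large number, to be chosen last. For $e=1,\dots,D$ put $\Lambda_e=D^{D(D+1-e)}$. Define slopes by $a_1=1$ and
\[
a_{i+1}=a_i\,\gamma^{-\Lambda_e}\qquad\text{for position $i$ in epoch $e$.}
\]
For digit $j$ in epoch $e$ define
\[
\tau_j(v)=\gamma^{\Lambda_eD^{v-D}}\quad(0\le v<D),\qquad T_j=\tau_j(D-1).
\]
The exponents here are increasing positive integers smaller than $\Lambda_e$. So consecutive values of $\tau_j$ differ by at least three, and
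\begin{equation}\label{eq:scale}
a_{i+1}T_j\le a_i/\gamma\qquad\text{for every position $i$ in digit $j$.}
\end{equation}

Choose numbers $\rho_j>0$ that decrease so quickly that $\sum_{k>j}\rho_kT_k<\rho_j$, and associate with $\beta$ the parameter value $\lambda(\beta)=\sum_j\rho_j\tau_j(v_j)$. For position $i$ in digit $j$, let $u_i$ be the digit value obtained by keeping the bits of digit $j$ before position $i$ and continuing with $10\cdots0$. Define
\begin{equation}\label{eq:residual}
r_i=\lambda(\beta)-\sum_{k<j}\rho_k\tau_k(v_k)-\rho_j\bigl(\tau_j(u_i)-1\bigr).
\end{equation}
If $\beta_i=1$, then $v_j\ge u_i$ and so $r_i\ge\rho_j$. If $\beta_i=0$, then $v_j<u_i$ and so $r_i\le-\rho_j$. The terms subtracted in~\eqref{eq:residual} depend only on the bits before position $i$.

\subsection{Links}

For each position $i$ create two \emph{terminals}: $x_i^1$ of weight $a_i\lambda$, and $x_i^0$ of weight $-a_i\lambda$. A set \emph{spells} a string $\beta$ on some positions if, at each such position $i$, it contains $x_i^{\beta_i}$ and omits $x_i^{1-\beta_i}$. The terminals will be connected by gadgets that share no other vertices.

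\begin{definition}
A \emph{link} is a directed graph with constant weights, attached to some of the terminals. Its \emph{inputs} are both terminals of each position in an initial part (possibly empty or complete) of one digit $j$. Its \emph{outputs} are terminals at later positions. It may add constants to the weights of its outputs, and these count as weights of the link. We require the following.
\begin{enumerate}
\item[(a)] Every subset of its terminals extends to a closure of the link. The largest weight of such an extension is the \emph{value} of the link.
\item[(b)] If the inputs spell a string $u$, the value is a number depending only on $u$, plus a term $\varphi_y(u)$ for each chosen output $y$. We call $\varphi_y(u)$ the \emph{force} on $y$.
\item[(c)] The absolute values of its weights sum to at most $Ca_i\rho_jT_j$, where $i$ is its first output position and $C$ depends only on $b$.
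\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:direct}
Given inputs in digit $j$, one output $y$ at position $i$, and any function $\varphi$ with $|\varphi|\le a_i\rho_jT_j$, there is a link with force $\varphi$ that has at most $D$ new vertices and $D^2$ edges.
\end{lemma}

\begin{proof}
Let $W=a_i\rho_jT_j$, and add $-W$ to the weight of $y$. For each input string $u$, create a vertex of weight $W+\varphi(u)\ge0$ that requires $y$ and the terminals spelling $u$. Properties (a)--(c) are immediate.
\end{proof}

\begin{lemma}\label{lem:shared}
Let digit $j$ lie in an earlier epoch than a given group. There is a link with at most $8Q$ new vertices and $O(DQ)$ edges, with all of digit $j$ as its input, that on input $v$ applies the force $a_i\rho_j\tau_j(v)$ to $x_i^0$ for every position $i$ in the group. Another link of the same size applies the opposite force to every $x_i^1$.
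\end{lemma}

\begin{proof}
Let the digit lie in epoch $e$ and the group in epoch $f>e$, and omit the subscript $j$. Number the positions of the group backwards from $0$ to $Q-1$, and write each number in base $D$ as a vector $g=(g_0,\dots,g_{D^2-1})$. Let $y_g$ be the terminal $x_i^0$ at that position. Its position has slope
\[
a(g)=a(0)\,\gamma^{\Lambda_f\sum_qg_qD^q},
\]
and we use this formula to define $a$ on all integer vectors. Put $q(v)=D(f-e-1)+v$, which is less than $D^2$, and let $\varepsilon_v$ be the unit vector in coordinate $q(v)$. Since $\Lambda_fD^{q(v)}=\Lambda_eD^{v-D}$, we have
\[
a(g+\varepsilon_v)=a(g)\,\tau(v).
\]
Let $Z$ be the set of all vectors $g+\varepsilon_v$. For each $v$ only $Q/D$ of them have a coordinate equal to $D$, so $|Z|\le2Q$.

For each $\pi\in\{0,1\}$, create a \emph{gate} $(g,\pi)$ of weight $-\rho Ta(g)$ for every $g$, and a \emph{reward} $(z,\pi)$ of weight $\rho a(z)$ for every $z\in Z$. For all $g$ and $v$, the reward $(g+\varepsilon_v,\pi)$ requires the gate $(g,\pi)$. The output $y_g$ requires both gates $(g,0)$ and $(g,1)$, and has $\rho Ta(g)$ added to its weight.

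Call a gate $(g,\pi)$ \emph{active for $v$} if $g_{q(v)}\equiv\pi\pmod2$. Call a reward $(z,\pi)$ active for $v$ if $z_{q(v)}\not\equiv\pi\pmod2$. Each $g$ has exactly one active gate. If an active reward $(z,\pi)$ requires an active gate $(g,\pi)$, then $z$ and $g$ differ in coordinate $q(v)$, so $z=g+\varepsilon_v$. The active vertices therefore induce a matching, which pairs each active gate $(g,\pi)$ with the reward $(g+\varepsilon_v,\pi)$, together with some isolated rewards.

Let $W$ be twice the total absolute weight of the gates and rewards. For each $v$ add two more vertices:
\begin{itemize}
\item a vertex $s_v$ of weight $W$, which requires the $b$ terminals spelling $v$ and all gates that are inactive for $v$;
\item a vertex $s'_v$ of weight $-W$, which is required by the other $b$ input terminals and by all rewards that are inactive for $v$.
\end{itemize}
The size bounds and property (c) are clear. For property (a), take all gates and all the vertices $s'_v$.

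For property (b), suppose the inputs spell $v$. For $u\ne v$ they force $s_u$ out and $s'_u$ in. A best extension contains $s_v$, since adding it with the gates it requires increases the weight. It omits $s'_v$, since dropping it with the rewards that require it increases the weight. So all inactive gates are in and all inactive rewards are out. These vertices and the isolated active rewards contribute an amount that depends only on $v$.

The matched pairs can now be optimized independently. The pair for $g$ has weight $\rho a(g)(\tau(v)-T)\le0$. If $y_g$ is not chosen, the pair contributes zero. If $y_g$ is chosen, the gate is forced in and the reward is taken. With the constant added to $y_g$, the contribution is then $\rho a(g)\tau(v)$, as required.

For the second link, reverse all edges, negate all weights, and exchange $x_i^0$ with $x_i^1$ at every position. Complementation maps its closures to those of the first link, and changes their weights by a constant. Inputs spelling $v$ still spell $v$, while chosen outputs become unchosen. The forces are therefore negated.
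\end{proof}

\subsection{The lower bound}

\begin{theorem}\label{thm:lower}
For all sufficiently large $n$ and all $m\ge n$, there is a weighted partial order with at most $n$ elements and at most $m$ covering pairs whose complexity is
\[
2^{\Omega\left(\sqrt{n\cdot\min\{\log(2+m/n),\ \log\log n\}}\right)}.
\]
\end{theorem}

\begin{proof}
For each position $i$, use links to apply to $x_i^1$ the terms subtracted in~\eqref{eq:residual}, multiplied by $-a_i$. Apply the opposite forces to $x_i^0$. For terms that come from the epoch of $i$, use Lemma~\ref{lem:direct}. There are at most $2N\cdot L/b$ such links, with at most $2N^2/b$ vertices in all. For terms that come from earlier epochs, use Lemma~\ref{lem:shared}. There are at most $2(N/b)(N/Q)$ such links, with at most $16N^2/b$ vertices in all. The resulting graph has $O(N^2/b)$ vertices and $O(DN^2/b)$ edges.

We claim that at $\lambda(\beta)$ every maximum closure spells $\beta$. Otherwise, let $i$ be the first position at which some maximum closure has a wrong terminal $y$, and let $i$ lie in digit $j$. Change the membership of $y$ and reoptimize the links, which is possible by (a). The links with output $y$ have correct inputs. By (b), these links and the weight of $y$ together gain $a_i|r_i|\ge a_i\rho_j$. The only other links affected have $y$ as an input. By (c) and~\eqref{eq:scale}, each of them loses at most $Ca_{i+1}\rho_jT_j\le Ca_i\rho_j/\gamma$. If $\gamma$ exceeds $C$ times the number of links, the weight has increased, a contradiction. Hence the complexity is at least $2^N$.

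Finally, let $b$ be the largest integer with $2^b\le\min\{2m/n,(\log n)^{1/3}\}$. Then $b\ge1$ and $bQD=n^{o(1)}$. So we can choose $L$ to make $N=\Theta(\sqrt{nb})$, with a constant small enough that the graph has at most $n$ vertices and at most $Dn/2\le m$ edges.
\end{proof}

Taking $d$ disjoint copies, each with its own parameter, multiplies the complexities. For $m=\Theta(n)$ and $d\le n/\log^2n$, the worst-case complexity with $d$ parameters is therefore $2^{\Theta(\sqrt{dn})}$.

\section{Bounded treewidth}

\subsection{Polytrees}

A \emph{polytree} is an oriented tree. We obtain many breakpoints by iterating a sawtooth function, a device familiar from lower bounds for neural networks~\cite{Tel}.

\begin{theorem}\label{thm:polytree}
For every $k\ge0$ there is a weighted polytree with $2^{k+1}-1$ vertices and complexity greater than $3^k$.
\end{theorem}

\begin{proof}
For a polytree with a designated root, define its \emph{margin} $g(\lambda)$ to be the best weight of a closure containing the root minus the best weight of a closure omitting it. Margins can be transformed as follows.
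\begin{itemize}
\item Changing the weight of the root adds a constant to $g$, and scaling all weights by a positive factor scales $g$.
\item Reversing all edges and negating all weights gives $-g$.
\item Identifying the roots of two polytrees, and adding their weights, adds their margins.
\item Attaching a new root of weight zero gives $\max(g,0)$ if the old root requires the new one, and $\min(g,0)$ if the new root requires the old one.
\end{itemize}
So from two copies of an $n$-vertex polytree with margin $g$ we can make a polytree with $2n+1$ vertices and margin $\psi(g)$, where
\[
\psi(x)=6\min\bigl(\max(x,-\tfrac13),\tfrac13\bigr)-3x.
\]
The function $\psi$ maps each third of $[-1,1]$ linearly onto $[-1,1]$. Start with a single vertex of weight $\lambda$ and repeat the construction $k$ times. The resulting margin changes sign $3^k$ times, and each time the root enters or leaves the optimal closure. Any one closure is optimal on an interval of parameter values, so the complexity exceeds $3^k$.
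\end{proof}

\subsection{Partial orders of low treewidth}

The \emph{size} of a graph is its number of vertices plus its number of edges. The next construction arranges copies of the bits along a binomial tree, as in lower bounds for first-fit coloring~\cite{GL}.

\begin{lemma}\label{lem:binomial}
For all $k,r\ge1$ there is a weighted covering graph of size at most $9k^22^{r-1}$, treewidth at most $4k-1$, and complexity at least $2^{kr}$.
\end{lemma}

\begin{proof}
Let $N=kr$. Take the tree whose root has rank $r$, and in which each node of rank $h$ has one child of each rank $1,\dots,h-1$. It has $2^{r-1}$ nodes. Give each node of rank $h$ its own terminals $x_i^0,x_i^1$ for the positions $(h-1)k<i\le hk$, with weights
\[
w(x_i^1)=\epsilon^i\Bigl(\lambda-\sum_{j\le i}2^{-j}\Bigr),\qquad w(x_i^0)=\epsilon^i\bigl(2^{-i}-\lambda\bigr),
\]
where $\epsilon>0$ is small. For each terminal $x_i^\sigma$ and each $j<i$, exactly one terminal $x_j^{1-\sigma}$ lies in the same node or one of its children. Add a \emph{connector} of weight $\epsilon^i2^{-j}$ that requires these two terminals.

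There are $k(k-1)$ connectors per node and $2k^2$ per tree edge, and each adds three to the size. This gives the size bound. For a tree-decomposition, use one bag for the terminals of each node together with those of its parent, and attach a three-vertex bag for each connector.

Given $\beta\in\{0,1\}^N$, let $\lambda=\sum_j\beta_j2^{-j}+2^{-N-1}$ and $r_i=\lambda-2^{-i}-\sum_{j<i}\beta_j2^{-j}$. Then $|r_i|\ge2^{-N-1}$, and $r_i>0$ exactly when $\beta_i=1$. We claim that a maximum closure contains each copy of $x_i^\sigma$ exactly when $\sigma=\beta_i$.

A maximum closure contains a connector exactly when it contains both of its terminals. Suppose that some terminal is wrong, and take one with the smallest position $i$. Counting its own weight and its connectors to earlier positions, including this terminal is worth $\epsilon^ir_i$ if it is $x_i^1$, and $-\epsilon^ir_i$ if it is $x_i^0$. Correcting it therefore gains at least $\epsilon^i2^{-N-1}$, and loses at most $\epsilon^{i+1}$ for each connector to a later position. For small $\epsilon$ this is a net gain, which proves the claim. So the complexity is at least $2^N$.
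\end{proof}

\begin{theorem}\label{thm:treewidth}
For $1\le t\le\sqrt M$, the largest complexity of a partial order whose covering graph has size at most $M$ and treewidth at most $t$ is $(2M/t^2)^{\Theta(t)}$. For fixed $t\ge3$, there are $n$-element orders of treewidth at most $t$ and complexity $\Omega(n^{\lfloor(t+1)/4\rfloor})$.
\end{theorem}

\begin{proof}
For $t\le2$, the lower bound follows from an antichain with pairwise nonparallel coefficient vectors, which has complexity $2M$. For $t\ge3$, let $k=\lfloor(t+1)/4\rfloor$, so that $9k^2\le t^2\le M$. Apply Lemma~\ref{lem:binomial} with $r=\lfloor\log(2M/(9k^2))\rfloor$. Then $2^r\ge\max\{2,M/t^2\}\ge(2M/t^2)^{1/2}$, which gives both lower bounds.

For the upper bound we use the recursion of~\cite{Epp}, but stop it early. Charge each edge to one of its endpoints. A weighted centroid of a tree-decomposition is then a bag whose removal leaves components of at most half the size. Branch on such a bag, and recurse on every child of size greater than $t^2$.

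The recursion has depth at most $h=\lceil\log(M/t^2)\rceil$, and each level multiplies the total size by at most $2^{t+1}$. So there are at most $2M\cdot2^{(t+1)h}$ subproblems. By Lemma~\ref{lem:branch}, each subproblem on which we branch contributes at most $2^{t+1}$ to the complexity. By Theorem~\ref{thm:upper}, each of the others contributes $2^{O(t)}$. Since $2^h\le2M/t^2$, the total is at most $2^{O(t)}(2M/t^2)^{t+2}=(2M/t^2)^{O(t)}$.
\end{proof}

\section{Bounded width}

By Dilworth's theorem, an order of width $w$ can be partitioned into $w$ chains. We fix such a partition and treat $w$ as a constant.

\subsection{Two chains}

\begin{lemma}\label{lem:two}
A partial order of width two has complexity $O(n)$.
\end{lemma}

\begin{proof}
Negating the weights exchanges the upper and lower hulls, so it is enough to find $O(n)$ downsets that include an optimum for every $\lambda$.

Consider first a \emph{one-sided} problem. A row contains $k$ red or blue items with linear weights, and we must choose a red item and a blue item to its right, of maximum total weight. Call a red item \emph{alive} at $\lambda$ if it is strictly heavier than every red item to its left. Call a blue item alive if it is strictly heavier than every blue item to its right. Among the optimal pairs at $\lambda$, take one whose items are farthest apart. Both items are alive. No item between them is alive, since it could replace one of them and give a heavier pair. So the pair is consecutive in the list of living items. Each item is alive on an interval of parameter values. As $\lambda$ increases, its insertion into the list creates at most two consecutive pairs and its deletion creates at most one. Thus $3k$ pairs suffice.

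Now describe a downset by the numbers $(x,y)$ of elements that it takes from the two chains. Its weight is the sum of a term depending on $x$ and a term depending on $y$. For each $x$, the feasible values of $y$ form a nonempty interval $[\alpha(x),\beta(x)]$, where $\alpha$ and $\beta$ are nondecreasing. Divide the values of $x$ greedily into runs: if run $i$ starts at $x_i$, put $y_i=\beta(x_i)$ and continue the run as long as $\alpha(x)\le y_i$. Let $y_0=-1$, and end the sequence $y_i$ with the length of the second chain. For $x$ in run $i$,
\[
y_{i-1}<\alpha(x)\le y_i\le\beta(x)\le y_{i+1}.
\]
So the feasible pairs with $x$ in run $i$ are those with $y\in(y_{i-1},y_i]$ and $y\ge\alpha(x)$, together with those with $y\in[y_i,y_{i+1}]$ and $y\le\beta(x)$. By monotonicity, each of these two families is a one-sided problem whose items are the values of $x$ and $y$ involved. All these problems together have $O(n)$ items.
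\end{proof}

\subsection{A hierarchy of segments}

A \emph{segment} is a set of consecutive elements of one chain. Two segments of different chains are \emph{adjacent} if a covering pair joins them. The merging process below is modeled on the bounded-degree contraction sequences of Guillemot and Marx~\cite{GM} and of twin-width~\cite{BKTW}.

\begin{lemma}\label{lem:segments}
There are partitions of the elements into segments, at levels $0,\dots,h$ with $h=O(\log n)$, with the following properties. Level $0$ consists of single elements and level $h$ of whole chains. Each segment above level $0$ is the union of one or two segments of the level below. Each segment is adjacent to at most $32w$ others of its level.
\end{lemma}

\begin{proof}
Consider the covering pairs whose lower element is in a chain $C$ and whose upper element is in another chain $C'$. They are ordered in the same way along both chains: if $v$ covers $u$ and $v'$ covers $u'$, with $u<u'$ and $v'\le v$, then $u<u'<v$, which is impossible. So if $C$ and $C'$ are divided into $p_C$ and $p_{C'}$ segments, these covering pairs create at most $p_C+p_{C'}$ adjacencies. Hence in any partition into $p$ segments the degrees sum to less than $4wp$.

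At level $0$ all degrees are at most $2w$. To form the next level, pair up consecutive segments within each chain, and merge each pair whose degrees sum to at most $32w$. This preserves the degree bound. If $p>16w$, there are at least $p/4$ pairs, and fewer than $p/8$ of them fail to merge. If $p\le16w$, all pairs merge. So the process ends after $O(\log n)$ levels.
\end{proof}

\subsection{Bounded-width algorithm}

\begin{theorem}\label{thm:width}
For every fixed $w\ge2$, a partial order $P$ of width $w$ has complexity $O(n\log^{w-2}n)$. Given the covering graph and a partition into $w$ chains, $\polygon(P)$ can be constructed in time $O(n\log^wn)$.
\end{theorem}

\begin{proof}
A set is \emph{convex} if it contains every element lying between two of its elements. Convex sets inherit their covering graphs from $P$. A \emph{subproblem} at level $\ell$ will be a connected convex set that meets each chain within a single segment of level $\ell$. Its \emph{signature} is the set of these segments, which is connected under adjacency. By the walk-counting argument of Theorem~\ref{thm:upper}, each segment belongs to at most $c_0=(32w)^{2w}$ possible signatures.

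The subproblems at level $h$ are the components of $P$. A subproblem $U$ is a leaf of the recursion if it meets at most two chains or has level $0$. Otherwise, in each chain where $U$ meets two segments of level $\ell-1$, choose as a \emph{pivot} its highest element in the lower segment, and branch on the pivots. Including a pivot leaves only elements of the upper segment of its chain, and excluding it leaves only elements of the lower segment. Deleting a downset and an upset preserves convexity, so the children are subproblems at level $\ell-1$. Comparable elements of a convex set lie in the same component, so the children from one branch meet disjoint sets of chains.

Let $\mu(k,\ell)$ be the largest number of nodes at level $\ell$ of the recursion that share one signature with at least $k$ segments. Then $\mu(k,h)\le1$ and $\mu(w+1,\ell)=0$. Fix a signature $\sigma$ at level $\ell-1$ with at least $k$ segments, and consider the parents of the nodes with this signature.
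\begin{itemize}
\item If a parent meets the same chains as $\sigma$, then $\sigma$ determines both the signature of the parent and the branch taken. Such a parent has at most one child with signature $\sigma$.
\item If a parent meets more chains, there are at most $c_0$ choices for its signature, and it has at most $2^w$ children with signature $\sigma$.
\end{itemize}
With $c=2^wc_0$, it follows that
\[
\mu(k,\ell-1)\le\mu(k,\ell)+c\,\mu(k+1,\ell).
\]
Downward induction on $k$ gives $\mu(k,\ell)\le(1+ch)^{w-k}$.

For $w\ge3$, each element therefore lies in at most $(h+1)\,c_0\,(1+ch)^{w-3}=O(\log^{w-2}n)$ subproblems that meet three or more chains. Every other subproblem is a component of $P$ or a child of one of these. So all subproblems together have $O(n\log^{w-2}n)$ elements, counted with multiplicity; this also holds trivially for $w=2$. Each leaf has complexity linear in its number of elements, by Lemma~\ref{lem:two} or because that number is at most $w$. Lemma~\ref{lem:branch} now gives the complexity bound.

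Each element is in $O(w)$ covering pairs, so the hierarchy takes time $O(n\log n)$ to build, and the children of a subproblem can be found in time linear in its size. A width-two leaf with $k$ elements can be solved in time $O(k\log^2k)$~\cite{Epp}. Combining polygons up the $O(\log n)$ levels takes time $O(n\log^{w-1}n)$. The total is $O(n\log^wn)$.
\end{proof}

\section{Conclusions}

We have shown that the parametric closure problem always has subexponential complexity. Up to a constant factor in the exponent, we have determined the worst case for orders of polylogarithmic average degree, for orders of given size and treewidth, and for minimum cuts with a given number of arcs. For dense orders, the exponent remains between $\sqrt{n\log\log n}$ and $\sqrt{n\log n}$. The exact exponent for polytrees, between $\log 3$ and $2$, is also open, as is whether any logarithmic factors are needed for bounded width.

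\begin{thebibliography}{99}\raggedright

\bibitem{ALM} M. Allman, V. Lo, and S. T. McCormick. Complexity of source-sink monotone 2-parameter min cut. arXiv:2107.09743, 2021.

\bibitem{BKTW} \'E. Bonnet, E. J. Kim, S. Thomass\'e, and R. Watrigant. Twin-width I: tractable FO model checking. \emph{J. ACM} 69(1), 2022.

\bibitem{Car} P. J. Carstensen. Complexity of some parametric integer and network programming problems. \emph{Math. Programming} 26:64--75, 1983.

\bibitem{ES} M. J. Eisner and D. G. Severance. Mathematical techniques for efficient record segmentation in large shared databases. \emph{J. ACM} 23(4):619--635, 1976.

\bibitem{Epp} D. Eppstein. The parametric closure problem. arXiv:1504.04073, 2015.

\bibitem{FHS} J. Fox, H. Huang, and B. Sudakov. On graphs decomposable into induced matchings of linear sizes. arXiv:1512.07852, 2015.

\bibitem{GGT} G. Gallo, M. D. Grigoriadis, and R. E. Tarjan. A fast parametric maximum flow algorithm and applications. \emph{SIAM J. Comput.} 18(1):30--55, 1989.

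\bibitem{GM} S. Guillemot and D. Marx. Finding small patterns in permutations in linear time. \emph{Proc. SODA}, 2014.

\bibitem{GL} A. Gy\'arf\'as and J. Lehel. On-line and first fit colorings of graphs. \emph{J. Graph Theory} 12:217--227, 1988.

\bibitem{KLW} M. Klimm, P. Lippke, and P. Warode. The complexity of continuous contract design over polymatroids. arXiv:2611.04934, 2026.

\bibitem{MW} C. Michini and Y. Wang. Polyhedral structures for parametric linear programs. arXiv:2612.23316, 2026.

\bibitem{Mul} K. Mulmuley. Lower bounds in a parallel model without bit operations. \emph{SIAM J. Comput.} 28(4):1460--1509, 1999.

\bibitem{Survey} L. Nemesch, S. Ruzika, C. Thielen, and A. Wittmann. A survey of exact and approximation algorithms for linear-parametric optimization problems. \emph{J. Global Optimization} 93:299--333, 2025.

\bibitem{OR} S. Onn and U. G. Rothblum. Convex combinatorial optimization. \emph{Discrete Comput. Geom.} 32:549--566, 2004.

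\bibitem{Pic} J.-C. Picard. Maximal closure of a graph and applications to combinatorial problems. \emph{Management Science} 22(11):1268--1272, 1976.

\bibitem{Rhy} J. M. W. Rhys. A selection problem of shared fixed costs and network flows. \emph{Management Science} 17(3):200--207, 1970.

\bibitem{Tar} \'E. Tardos. A strongly polynomial minimum cost circulation algorithm. \emph{Combinatorica} 5(3):247--255, 1985.

\bibitem{Tel} M. Telgarsky. Benefits of depth in neural networks. \emph{Proc. COLT}, 2016.

\end{thebibliography}
\end{document}
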